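\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{exa}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Donsker--Varadhan asymptotics for random walks on polycyclic groups and solvable groups of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $n^{-1/3}\log\mu^{(2n)}(e)$ converges for every symmetric generating measure $\mu$ with finite second moment on a polycyclic group or, more generally, on a finitely generated amenable subgroup of $GL_k(\Q)$. The limit is given by a Faber--Krahn problem for polyhedra. We also find the exact constants for the spectral distribution and the spectral profile, and give an application to wreath products.
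\end{abstract}

\section{Introduction}

This paper determines the constant in a classical estimate. Let $G$ be a polycyclic group of exponential growth and $\mu$ a symmetric probability measure with finite generating support. For large $n$,
\begin{equation}\label{order}
\exp(-Cn^{1/3})\le \mu^{(2n)}(e)\le \exp(-cn^{1/3}).
\end{equation}
The upper bound is due to Varopoulos \cite{Va} (see also \cite{HSC}) and the lower bound to Alexopoulos \cite{Al}; see \cite{He} for Lie groups. Pittet and Saloff-Coste extended (\ref{order}) to measures with finite second moment \cite{PSC1} and to solvable groups of finite rank (\cite{PSC3}, see also \cite{KL}). These arguments lose constant factors and do not decide whether $n^{-1/3}\log\mu^{(2n)}(e)$ converges.

Exact logarithmic asymptotics are known for switch--walk--switch walks on wreath products over $\Z^d$ \cite{PSC2,Re,SZ}. There the return probability is a functional of the local times of a walk on $\Z^d$, and the method of Donsker and Varadhan \cite{DV} applies. Saloff-Coste and Zheng \cite{SZ}, who treat the general form of this situation, point out how few groups have known asymptotics of this precision. We obtain them for all polycyclic groups of exponential growth, where no formula in terms of local times is available.

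Call $\mu$ \emph{admissible} if it is a symmetric probability measure whose support generates $G$ and $\sum|g|^2\mu(g)<\infty$, where $|g|$ is a word length. Let $\Delta$ be right convolution by $\delta_e-\mu$ on $\ell^2(G)$, let $\E_\mu(f)=\langle\Delta f,f\rangle$, and let $E_\lambda$ be the spectral projection of $\Delta$ on $[0,\lambda]$. The spectral distribution and the spectral profile are
\[
\N_\mu(\lambda)=\langle E_\lambda\delta_e,\delta_e\rangle,\qquad
\Lambda_\mu(v)=\inf\{\E_\mu(f):\|f\|_2=1,\ \#\mathrm{supp}f\le v\}.
\]

\begin{theo}\label{intro1}
Let $G$ be a finitely generated amenable subgroup of $GL_k(\Q)$ which is not virtually nilpotent, for instance a polycyclic group of exponential growth. For every admissible $\mu$ there is $\kappa\in(0,\infty)$ such that
\[
\lim_{n\to\infty}\frac{\log\mu^{(2n)}(e)}{n^{1/3}}=-3\left(\frac{\kappa^2}{2}\right)^{1/3},
\]
\[
\lim_{\lambda\to0}\sqrt{\lambda}\,\log\N_\mu(\lambda)=-\kappa,\qquad
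\lim_{v\to\infty}(\log v)^2\Lambda_\mu(v)=\kappa^2 .
\]
\end{theo}

The theorem covers all finitely generated, virtually torsion-free solvable groups of finite Pr\"ufer rank, since they are linear over $\Q$ \cite{LR}, unless they are virtually nilpotent. For the orders of magnitude of $\N_\mu$ and $\Lambda_\mu$, see \cite{BPS}.

The constant $\kappa$ depends on $\mu$ only through one covariance matrix. Here is its value in the simplest case. For a positive definite matrix $Q$ and an open set $\Omega\subset\R^d$, let $\lambda_1(Q,\Omega)$ be the bottom of the Dirichlet spectrum of $-\frac12\mathrm{div}(Q\nabla)$ in $\Omega$.

\begin{theo}\label{intro2}
Let $G=\Z^r\rtimes\Z^d$ have exponential growth. Let the linear forms $\chi_1,\dots,\chi_r$ on $\R^d$ be the logarithms of the moduli of the eigenvalues of the action, with multiplicity. Let $Q$ be the covariance of the image of $\mu$ in $\Z^d$. Then
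\[
\kappa=\inf_\Omega\Big\{\sqrt{\lambda_1(Q,\Omega)}\ \sum_{i=1}^r\sup_\Omega\chi_i\Big\},
\]
the infimum being over non-empty bounded open sets $\Omega\subset\R^d$.
\end{theo}

In the Donsker--Varadhan theorem the eigenvalue competes with the volume of $\Omega$. Here it competes with a sum of widths, and polyhedra take the place of balls. The general formula is in Theorem \ref{main}. It involves $p$-adic weights and the commutator structure of the group. The eigenvalues of the action do not determine it (Example \ref{heis}).

The difficult half is the upper bound on $\N_\mu$, which has two steps. First we add a small continuous noise to each step of the walk, so that the walk lives on a locally compact group. Shalom's property $H_{FD}$ shows that this changes the bottom of the spectrum only by a factor close to $1$. Next we decompose the noisy walk according to its projection to $\Z^d$, and run each piece forward and backward several times. The repetition produces the commutators, and a trace inequality converts the resulting density bound into a bound on $\N_\mu$.

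Several ingredients are borrowed. Conditioning on the abelian projection goes back to the proofs of (\ref{order}). Real and $p$-adic hulls of these groups are used in \cite{CT}. The harmonic cocycles built from low spectral subspaces are as in \cite{Sh,Oz}. Our volume functional is a logarithmic, multi-parameter form of the ball volume formula of Nagel, Stein and Wainger \cite{NSW}. We do not treat measures with infinite second moment.

Throughout, $f\sim g$ means $f/g\to1$, and $C$ denotes constants whose value may change.

\section{Solvable subgroups of $GL_k(\Q)$}\label{sec-str}

Call a finitely generated $G\le GL_k(\Q)$ \emph{reduced} if its Zariski closure $\mathbf G$ is connected and solvable and $G/N$ is free abelian, where $N$ is the intersection of $G$ with the unipotent radical $\mathbf G_u$. By the Tits alternative, every finitely generated amenable subgroup of $GL_k(\Q)$ has a reduced subgroup of finite index. In this section $G$ is reduced, and $g\mapsto\bar g$ is the projection onto $G/N=\Z^d$. The facts we use on algebraic groups and nilpotent lattices are in \cite{Bo,Ra}.

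\subsection{Weights}

Let $\mathbf U$ be the Zariski closure of $N$ and $\fu$ its rational Lie algebra, of dimension $r$ and nilpotency class $s$. Write $\mathbf G=\mathbf G_u\rtimes\mathbf T$, with $\mathbf T$ a torus defined over $\Q$. The projection to $\mathbf T$ identifies $\Z^d$ with a subgroup of $\mathbf T(\Q)$.

Let $\mathbf Z$ be the centralizer of $\mathbf T$ in $\mathbf G_u$. Since $\mathbf G/\mathbf U$ is abelian, the Lie algebra of $\mathbf G_u$ is the sum of those of $\mathbf U$ and $\mathbf Z$. Hence $\mathbf G(\Q)=\mathbf U(\Q)\mathbf Z(\Q)\mathbf T(\Q)$. Fix a finite symmetric generating set $\Sigma$ of $G$ and, for $g\in\Sigma$, write
\[
g=n_gc_g,\qquad n_g\in\mathbf U(\Q),\quad c_g\in\mathbf Z(\Q)\mathbf T(\Q).
\]
The $c_g$ generate a nilpotent group $H$. It also projects onto $\Z^d$, with $\bar c_g=\bar g$.

Let $S$ consist of $\infty$ and the primes dividing a denominator of an element of $\Sigma$. Put $\Q_\infty=\R$. For $p\in S$, the group $\Z^d\le\mathbf T(\Q)$ acts semisimply on $\fu_p=\fu\otimes\Q_p$. Grouping the eigenvalues by absolute value gives
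\[
\fu_p=\bigoplus_\chi\fu_{p,\chi},\qquad [\fu_{p,\chi},\fu_{p,\chi'}]\subset\fu_{p,\chi+\chi'}.
\]
Here $\chi$ runs over linear forms on $\R^d$, and all eigenvalues of $x\in\Z^d$ on $\fu_{p,\chi}$ have $p$-adic absolute value $e^{\chi(x)}$. Set $r_\chi=\sum_{p\in S}\dim\fu_{p,\chi}$. The \emph{weights} are the $\chi$ with $r_\chi>0$; they form a finite set $\mathcal R$. At primes outside $S$ all eigenvalues have absolute value $1$, so the product formula gives
\begin{equation}\label{product}
\sum_{\chi\in\mathcal R}r_\chi\,\chi=0 .
\end{equation}
If all weights vanish, the eigenvalues are roots of unity, so $\mathbf T$ is central and $G$ is nilpotent.

Fix a basis $e_1,\dots,e_r$ of $\fu_p$ with $e_i\in\fu_{p,\chi_i}$, and let $|\cdot|$ be the sup norm in this basis. The group $\mathbf Z$ is unipotent and commutes with $\mathbf T$. So if $\gamma\in H$ has word length at most $n\ge2$, then $\Ad(\gamma)$ preserves each $\fu_{p,\chi}$ and
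\begin{equation}\label{Ad}
|\Ad(\gamma)X|\le n^Ce^{\chi(\bar\gamma)}|X|,\qquad X\in\fu_{p,\chi}.
\end{equation}
Let $U_S=\prod_{p\in S}\mathbf U(\Q_p)$, and embed rational matrices diagonally. For $g_i\in\Sigma$, $y_i\in U_S$ and $\gamma_i=c_{g_1}\cdots c_{g_i}$, we have
\begin{equation}\label{path}
y_0g_1y_1\cdots g_ny_n=y_0\prod_{i=1}^n\Big[(\gamma_{i-1}n_{g_i}\gamma_{i-1}^{-1})(\gamma_iy_i\gamma_i^{-1})\Big]\cdot\gamma_n .
\end{equation}

\subsection{The locally compact hull}

Let $\widehat N$ be the closure of $N$ in $\prod_{p\in S\setminus\{\infty\}}\mathbf U(\Q_p)$, and set $U=\mathbf U(\R)\times\widehat N$.

\begin{lem}
The subgroup $U$ is open in $U_S$, is normalized by $G$, and contains $N$ as a cocompact lattice.
\end{lem}

\begin{proof}
The group $N$ is discrete because the ring of $S$-integers is discrete in $\prod_{p\in S}\Q_p$. Every element of $N$ has a power in $N_0=N\cap GL_k(\Z)$. So $N_0$ is Zariski dense in $\mathbf U$ and has finite index in $\mathbf U(\Z)$. Therefore $\mathbf U(\R)=N_0D_0$ with $D_0$ compact, and the closure $K_0$ of $N_0$ in $\prod_{p\neq\infty}\mathbf U(\Q_p)$ is compact and open. Hence $\widehat N=NK_0$ is open and $U=N(D_0\times K_0)$. Finally $G$ normalizes $N$, and thus $U$.
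\end{proof}

The \emph{hull} of $G$ is $\widetilde G=GU$, with the topology in which $U$ is open. We have $\widetilde G/U=\Z^d$, and $\widetilde G$ is unimodular by (\ref{product}). Fix a relatively compact Borel set $D\subset U$ such that $U=\bigsqcup_{n\in N}nD$, and normalize Haar measure so that $D$ has measure $1$. Then $\widetilde G=\bigsqcup_{g\in G}gD$.

\subsection{The volume functional}

For a word $I=(i_1,\dots,i_l)$ with $1\le l\le s$, and $h\in\R^{\mathcal R}$, set
\[
e_I=[e_{i_1},[e_{i_2},\dots,e_{i_l}]]\in\fu_p,\qquad h_I=h_{\chi_{i_1}}+\dots+h_{\chi_{i_l}} .
\]

\begin{defin}
Let $\V_p(h)$ be the maximum of $\sum_{I\in\mathcal I}h_I$ over all families of words $\mathcal I$ such that $(e_I)_{I\in\mathcal I}$ is a basis of $\fu_p$. Set $\V(h)=\sum_{p\in S}\V_p(h)$. For a non-empty bounded set $\Omega\subset\R^d$, set $\V(\Omega)=\V(h)$, where $h_\chi=\sup_\Omega\chi$.
\end{defin}

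The function $h\mapsto\V(h)$ is non-decreasing, Lipschitz and positively homogeneous. One-letter words give
\begin{equation}\label{Vlow}
\V(h)\ge\sum_\chi r_\chi h_\chi ,
\end{equation}
with equality when $N$ is abelian. Each $e_I$ has weight $\chi_{i_1}+\dots+\chi_{i_l}$, so (\ref{product}) shows that $\V(\Omega+x)=\V(\Omega)$.

Given $h\in[0,\infty)^{\mathcal R}$ and $p\in S$, choose $\tau_i\in\Q_p$ with $|\tau_i|_p$ within a fixed factor of $e^{h_{\chi_i}}$. Let $f_i=\tau_ie_i$, and let $f_I$ be the corresponding brackets. Choose a family $\mathcal I$ attaining $\V_p(h)$. The \emph{$h$-coordinates} on $\fu_p$ are the coordinates in the basis $(f_I)_{I\in\mathcal I}$, and $\|\cdot\|_h$ is the sup norm in these coordinates. We identify $\mathbf U(\Q_p)$ with $\fu_p$ by the exponential map, which preserves Haar measure. The next lemma is proved in the appendix.

\begin{lem}\label{box}
The following hold with constants independent of $h$.
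\begin{enumerate}
\item In $h$-coordinates, the vectors $f_i$ and the structure constants of $\fu_p$ are bounded.
\item Haar measure is, within a bounded factor, $e^{\V_p(h)}$ times the standard measure in $h$-coordinates.
\item If $y_i\in\mathbf U(\Q_p)$ and $\|y_i\|_h\le B$ with $B\ge1$, then $\|y_1\cdots y_n\|_h\le C(nB)^s$.
\item Let $\gamma\in H$ have length at most $n\ge 2$, with $\chi(\bar\gamma)\le h_\chi$ for all weights $\chi$. Then $\|\Ad(\gamma)X\|_h\le n^C|X|$ for all $X$. If $\chi_i(\bar\gamma)=h_{\chi_i}$, then $|\Ad(\gamma^{-1})f_i|\le n^C$.
\end{enumerate}
\end{lem}

\section{The variational formula}

Let $G$ and $\mu$ be as in Theorem \ref{intro1}, and let $G_0$ be a reduced subgroup of finite index $\iota$. Let $\mu_0$ be the law of the walk at its first return to $G_0$. It is admissible on $G_0$: symmetry follows by reversing paths, and the second moment is finite by Wald's identity, since the return time has exponential tails.

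Let $\V$ be the volume functional of $G_0$, and let $Q$ be $\iota^{-1}$ times the covariance of the image of $\mu_0$ in $\Z^d$. The mean return time is $\iota$. So if $g\mapsto\bar g$ extends to a homomorphism $G\to\R^d$, then $Q$ is the covariance of the image of $\mu$.

\begin{theo}\label{main}
The three limits in Theorem \ref{intro1} hold with
\begin{equation}\label{kappa}
\kappa=\inf_\Omega\ \V(\Omega)\sqrt{\lambda_1(Q,\Omega)},
\end{equation}
where $\Omega$ runs over non-empty bounded open subsets of $\R^d$. Moreover $0<\kappa<\infty$.
\end{theo}

The proof occupies Section \ref{sec-proof}, but positivity can be checked now. Fix a weight $\chi\ne0$ and translate $\Omega$ so that it contains $0$. By (\ref{product}) and (\ref{Vlow}), $|\chi|\le\V(\Omega)$ on $\Omega$. So $\Omega$ lies in a slab of width $C\V(\Omega)$, and $\lambda_1(Q,\Omega)\ge c\,\V(\Omega)^{-2}$.

Theorem \ref{intro2} follows from the equality case of (\ref{Vlow}). To see this, embed $\Z^r\rtimes\Z^d$ by its affine action on $\Q^r$ together with the diagonal matrix $(2^{x_1},\dots,2^{x_d})$, so that $N=\Z^r$.

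\begin{rem}
If the weights span the dual of $\R^d$, we may replace $\Omega$ by the polytope $\{x:\chi(x)<\sup_\Omega\chi\text{ for all weights }\chi\ne0\}$. This keeps $\V$ and does not increase $\lambda_1$, so (\ref{kappa}) is a problem in finitely many variables. For abelian $N$ it is the variational form of Jerison's Minkowski problem for the first eigenvalue \cite{Je}, and (\ref{product}) is the balancing condition of that problem. We do not use this connection.
\end{rem}

\section{Examples and an application to wreath products}

\begin{exa}[Commutators contribute]\label{heis}
When $d=1$ and $Q=\sigma^2$, we have $\kappa^2=\frac12\pi^2\sigma^2\V((0,1))^2$. Let $A\in SL_2(\Z)$ have an eigenvalue $\beta>1$. For $\Z^3\rtimes_{A\oplus1}\Z$ we find $\V((0,1))=\log\beta$.

Now replace $\Z^3$ by the Heisenberg group, with an automorphism inducing $A$ on the abelianization. The weights are unchanged. But the bracket $[e_1,e_2]$ can replace the central basis vector, and $\V((0,1))=2\log\beta$. For equal $\sigma$, the limits of $n^{-1/3}\log\mu^{(2n)}(e)$ on the two groups differ by the factor $2^{2/3}$.
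\end{exa}

\begin{exa}[Totally real cubic fields]
Let $\mathcal O$ be the ring of integers of such a field and $G=\mathcal O\rtimes\mathcal O^\times$. The logarithmic embedding maps the units to the plane $x_1+x_2+x_3=0$, and the weights are the three coordinates. The competing polytopes are equilateral triangles of side $\sqrt2\,\V$. If $Q=\sigma^2I$ on this plane, then $\kappa^2=4\pi^2\sigma^2/3$ and
\[
\log\mu^{(2n)}(e)\sim-3\,(2\pi^2\sigma^2n/3)^{1/3}.
\]
\end{exa}

\begin{exa}[$p$-adic weights]
Let $G=\Z[1/6]\rtimes\Z^2$, where $(a,b)$ acts by $2^a3^b$. In the coordinates $x=a\log2$, $y=b\log3$, the weights at $\infty,2,3$ are $x+y$, $-x$, $-y$. The polytopes are right isosceles triangles with legs $\V$. If $Q=\sigma^2I$ in these coordinates, then $\kappa^2=5\pi^2\sigma^2/2$.
\end{exa}

Theorem \ref{intro1} also supplies the information on the lamp group that the results of \cite{SZ} require.

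\begin{theo}
Let $G$ and $\mu$ be as in Theorem \ref{intro1}, with $\mu(e)>0$. Let $\phi$ be a symmetric probability measure on $\Z^m$ with generating support and $\phi(0)>0$. Assume that $n^{-E}(\phi^{(n)})$ converges weakly to a full operator-stable law $\eta$ with exponent $E$ and Dirichlet form $\E_\eta$. Set $\tau=\tr E$. Then $q=\mu*\phi*\mu$ on $G\wr\Z^m$ satisfies
\[
\lim_{n\to\infty}\frac{\log q^{(2n)}(e)}{(2n)^{\frac{1+2\tau}{3+2\tau}}}
=-\inf_f\Big\{\E_\eta(\sqrt f,\sqrt f)+3\Big(\frac{\kappa^2}2\Big)^{1/3}\int f^{1/3}\Big\},
\]
where $f$ runs over smooth compactly supported probability densities on $\R^m$.
\end{theo}

\begin{proof}
The sequence $F(n)=-\log\mu^{(2n)}(e)$ is increasing and concave, with $F(0)=0$. By Theorem \ref{intro1}, $F(n)\sim cn^{1/3}$ with $c=3(\kappa^2/2)^{1/3}$. So its linear interpolation satisfies the scaling assumption of \cite{SZ}, with $a_n\sim n^{2/(3+2\tau)}$ and limit function $cy^{1/3}$. Under that assumption, \cite[Theorem 4.4]{SZ} states that $(a_{2n}/2n)\log q^{(2n)}(e)$ converges to the right-hand side.
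\end{proof}

\section{Proof of the main theorem}\label{sec-proof}

\subsection{Reduction to two estimates}

We will prove
\begin{align}
\limsup_{v\to\infty}\ (\log v)^2\Lambda_\mu(v)&\le\kappa^2,\label{L}\\
\limsup_{\lambda\to0}\ \sqrt\lambda\,\log\N_\mu(\lambda)&\le-\kappa.\label{U}
\end{align}

\begin{lem}
Estimates \emph{(\ref{L})} and \emph{(\ref{U})} imply the three limits in Theorem \ref{intro1}.
\end{lem}

\begin{proof}
Let $f$ be a unit vector supported on at most $v$ points, with $\E_\mu(f)\le\lambda$. For $\epsilon>0$,
\[
\frac{\epsilon}{1+\epsilon}\le\|E_{(1+\epsilon)\lambda}f\|_2^2\le\|f\|_1^2\,\N_\mu((1+\epsilon)\lambda)\le v\,\N_\mu((1+\epsilon)\lambda).
\]
So (\ref{L}) gives the lower bound matching (\ref{U}), and (\ref{U}) gives the lower bound matching (\ref{L}).

Let $I(n)=\int_{[0,1]}(1-\lambda)^nd\N_\mu(\lambda)$. Since $\mu^{(2n-1)}(e)\ge0$, we have $I(2n)\le\mu^{(2n)}(e)\le2I(2n-1)$. By Laplace's method,
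\[
\log I(n)\sim-\min_{\lambda>0}\,(n\lambda+\kappa\lambda^{-1/2})=-3(\kappa^2n/4)^{1/3}.\qedhere
\]
\end{proof}

We use von Neumann dimension \cite{Lu} through the following observation. Suppose that $\E_\mu(f)\le\lambda\|f\|_2^2$ on a closed left-invariant subspace $\mathcal H\subset\ell^2(G)$. Then $E_\lambda$ is injective on $\mathcal H$, so
\begin{equation}\label{minmax}
\dim_G\mathcal H\le\N_\mu(\lambda).
\end{equation}

\begin{lem}
It suffices to prove \emph{(\ref{L})} and \emph{(\ref{U})} when $G$ is reduced. For \emph{(\ref{U})} we may also assume that $\mu$ is finitely supported.
\end{lem}

\begin{proof}
The constant (\ref{kappa}) for $(G_0,\mu_0)$ is $\sqrt\iota\,\kappa$. Comparing $f$ with its right translates by coset representatives gives
\begin{equation}\label{cosets}
\big|\,\|f\|_2-\sqrt\iota\,\|f|_{G_0}\|_2\,\big|\le C\,\E_\mu(f)^{1/2},\qquad f\in\ell^2(G).
\end{equation}
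By the Dirichlet principle, $\E_{\mu_0}(f|_{G_0})\le\E_\mu(f)$, with equality when $f$ is harmonic off $G_0$.

For small $\lambda$, restriction to $G_0$ is therefore bounded below on the range of $E_\lambda$. The Rayleigh quotients on its image are at most $(1+o(1))\iota\lambda$. By (\ref{minmax}) for $G_0$, we get $\iota\N_\mu(\lambda)\le\N_{\mu_0}((1+o(1))\iota\lambda)$. This transfers (\ref{U}).

Next let $f_0\ge0$ be a unit vector on $G_0$ with at most $v$ points in its support and $\E_{\mu_0}(f_0)=o(1)$. Its harmonic extension $f$ satisfies $\|f\|_1=\iota\|f_0\|_1\le\iota\sqrt v$, and $\|f\|_2^2=\iota+o(1)$ by (\ref{cosets}). The function $(f-\epsilon/\|f\|_1)_+$ has at most $\iota^2v/\epsilon$ points in its support. Its squared norm is at least $\|f\|_2^2-2\epsilon$, and its energy is at most $\E_{\mu_0}(f_0)$. This transfers (\ref{L}).

Finally, move to $e$ the mass that $\mu$ gives to the complement of a large ball. This decreases the Dirichlet form, so by (\ref{minmax}) it can only increase $\N_\mu$. As the ball grows, the covariance converges to $Q$, and the constant (\ref{kappa}) converges to $\kappa$.
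\end{proof}

From now on $G$ is reduced, and we use the notation of Section \ref{sec-str}.

\subsection{Upper bound on the spectral profile}

\begin{pro}
Let $\Omega\subset\R^d$ be non-empty, bounded and open, and let $\epsilon>0$. For all large $L$,
\[
\Lambda_\mu\big(e^{L(\V(\Omega)+\epsilon)}\big)\le\frac{\lambda_1(Q,\Omega)+\epsilon}{L^2}.
\]
Consequently \emph{(\ref{L})} holds.
\end{pro}

\begin{proof}
Fix $\delta\in(0,1)$, and consider the symmetric substochastic matrix
\[
P(x,y)=\mu\{g:\bar g=y-x,\ |g|\le\delta L\},\qquad x,y\in L\Omega\cap\Z^d .
\]
Let $\theta$ be its top eigenvalue. Test $P$ on $\varphi(\cdot/L)$, with $\varphi\in C_c^\infty(\Omega)$. The second moment of $\mu$ is finite, so $L^2\mu\{|g|>\delta L\}\to0$. By dominated convergence,
\[
\limsup_{L\to\infty}L^2(1-\theta)\le\lambda_1(Q,\Omega).
\]
If $x_0$ is a maximum point of a non-negative top eigenvector, then $\sum_yP^n(x_0,y)\ge\theta^n$ for all $n$.

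Take $n=\lceil L^4\rceil$. Let $A$ be the set of products of at most $n$ elements of length at most $\delta L$, all of whose partial products project into $L\Omega-x_0$. We claim that, for large $L$,
\begin{equation}\label{count}
\log\#A\le L\V(\Omega)+C\delta L .
\end{equation}
Expanding the factors, write $g\in A$ as a word of length at most $L^6$ in $\Sigma$. Every prefix projects to a point $x$ such that
\[
\chi(x)\le h_\chi:=\sup_{L\Omega-x_0}\chi+C\delta L\qquad\text{for all }\chi\in\mathcal R .
\]
Here $h\ge0$ and $\V(h)\le L\V(\Omega)+C\delta L$. By (\ref{path}) and Lemma \ref{box}(3)--(4), we have $g=y\gamma$, where $\gamma\in H$ has length at most $L^6$, and $y\in\mathbf U(\Q)$ satisfies $\|y\|_h\le L^C$ at every $p\in S$.

As $H$ is nilpotent, there are at most $L^C$ choices for $\gamma$. For fixed $\gamma$, the possible $y$ lie in a single coset $Ny_0$. Choose a bounded neighborhood $O$ of $e$ in $U_S$ such that the sets $Oz$, $z\in N$, are disjoint. Then the sets $Oy$ are disjoint. They lie in a product of $\|\cdot\|_h$-balls of radius $L^C$, by Lemma \ref{box}(3)--(4) with $\gamma=e$. That product has measure at most $L^Ce^{\V(h)}$ by Lemma \ref{box}(2). This proves (\ref{count}).

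Let $\lambda(A)$ be the lowest Dirichlet eigenvalue of $\Delta$ in $A$. The walk started at $e$ stays in $A$ for $n$ steps with probability at least $\theta^n$ and at most $(\#A)^{1/2}(1-\lambda(A))^n$. Since $\log\#A=O(L)$, we get $\lambda(A)\le1-\theta+O(L^{-3})$. It remains to take $\delta$ small.
\end{proof}

\subsection{Passing to the hull}

From now on $\mu$ is finitely supported, and $\Sigma$ contains its support. A cocycle for a unitary representation $\pi$ is a map $b$ with $b(gg')=b(g)+\pi(g)b(g')$. It is \emph{harmonic} if $\sum_g\mu(g)b(g)=0$. For the inner product $\sum_g\mu(g)\langle b(g),b'(g)\rangle$, harmonic cocycles are orthogonal to coboundaries. So a harmonic cocycle which is a limit of coboundaries is zero.

We use the following result, due to Shalom \cite{Sh} for polycyclic groups and to Cornulier and Tessera \cite{CT} in general.

\begin{theo}[Property $H_{FD}$]\label{HFD}
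Let $G$ be a finitely generated solvable group of finite Pr\"ufer rank. If a unitary representation of $G$ has no non-zero finite dimensional subrepresentation, then each of its cocycles is a limit of coboundaries.
\end{theo}

Our $G$ has finite rank, being an extension of $\Z^d$ by a subgroup of $\mathbf U(\Q)$.

\begin{lem}\label{harm}
Every harmonic cocycle of $G$ takes its values in the space of $N$-invariant vectors.
\end{lem}

\begin{proof}
Decompose the representation into finite dimensional irreducible ones and a part with no finite dimensional subrepresentation. The components of the cocycle are harmonic, and the last one vanishes by Theorem \ref{HFD}. As $N$ is normal, it remains to show that a harmonic cocycle $b$ vanishes when $\pi$ is finite dimensional and has no non-zero $N$-invariant vector.

First, $H^1(N,\sigma)=0$ for every non-trivial irreducible finite dimensional unitary representation $\sigma$ of the nilpotent group $N$. Indeed, if a central element $z$ acts by a scalar $\zeta\ne1$, then any cocycle $c$ satisfies $(\zeta-1)c(n)=(\sigma(n)-1)c(z)$, so it is a coboundary. Otherwise the same identity shows that $c(z)$ is invariant, hence zero, for all central $z$. We then pass to the quotient by the center and use induction.

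So $b$ differs by a coboundary from a cocycle $b'$ which vanishes on $N$. For $n\in N$ we have $\pi(n)b'(g)=b'(ng)=b'(g\cdot g^{-1}ng)=b'(g)$. Thus $b'=0$. So $b$ is a harmonic coboundary, and $b=0$.
\end{proof}

For $u\in U$, let $[u]$ be the image of its real component in the vector space $\mathbf U(\R)^{\rm ab}$. Choose $n_1,\dots,n_l\in N$ whose images form a basis, and write $[u]=\sum_it_i(u)[n_i]$. Define $J:\ell^2(G)\to L^2(\widetilde G)$ by linear interpolation:
\[
Jf(gu)=f(g)+\sum_it_i(u)\big(f(gn_i)-f(g)\big),\qquad g\in G,\ u\in D .
\]
The operator $J$ is bounded and commutes with left translation by $G$.

For a finite measure $\omega$ on $\widetilde G$, set $R_\omega F(x)=\int F(xy)\,\omega(dy)$. The norm of $R_\omega$ on $L^2(\widetilde G)$ is at most the mass of $\omega$. Its adjoint is $R_{\check\omega}$, where $\check\omega$ is the reflected measure, and $R_\omega R_{\omega'}=R_{\omega*\omega'}$.

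Let $\nu$ be the law of $(\exp\xi_p)_{p\in S}$, where the $\xi_p$ are independent and uniform on balls centered at $0$ in $\fu_p$. We take the balls small enough that $\nu$ is supported in $U$. The noisy walk is driven by the symmetric measure
\[
\widetilde\mu=\nu*\mu*\nu .
\]

\begin{pro}\label{transfer}
Let $\epsilon>0$, and let the real ball defining $\nu$ be small enough. For all small $\lambda$ and all unit vectors $f$ in the range of $E_\lambda$, we have $\|Jf\|_2\ge1/2$ and
\[
\langle(I-R_{\widetilde\mu})Jf,Jf\rangle\le(1+\epsilon)\lambda\|Jf\|_2^2 .
\]
\end{pro}

\begin{proof}
Let $\rho(g)f=f(\cdot\,g)$ and $\beta(g)=\lambda^{-1/2}(\rho(g)f-f)$. This is a cocycle, with
\[
\tfrac12\sum_g\mu(g)\|\beta(g)\|^2\le1,\qquad\Big\|\sum_g\mu(g)\beta(g)\Big\|\le\sqrt\lambda .
\]
In particular $\|\beta(g)\|\le C|g|$, and $\|Jf\|_2=1+O(\sqrt\lambda)$.

Consider any sequence of pairs $(\lambda,f)$ with $\lambda\to0$. In a Hilbert space ultraproduct, the $\beta$ define a harmonic cocycle $b$ for a unitary representation $\pi$, with $\frac12\sum\mu(g)\|b(g)\|^2\le1$. By Lemma \ref{harm}, $b|_N$ is a homomorphism, and $b(gng^{-1})=\pi(g)b(n)$. Since $\mathbf U(\Q)$ is the rational Malcev completion of $N$, such a homomorphism is a linear function of $[n]$. So the homomorphism
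\[
\ell(u)=\sum_it_i(u)b(n_i),\qquad u\in U,
\]
extends $b|_N$ and satisfies $\ell(gug^{-1})=\pi(g)\ell(u)$.

Let $y=w_1gw_2$, with $w_1,w_2\in\mathrm{supp}\,\nu$ and $g\in\mathrm{supp}\,\mu$. For $u\in D$, write $uy=ngu'$ with $n\in N$ and $u'\in D$. As a function of $x\in G$, the difference $\lambda^{-1/2}(Jf(xuy)-Jf(xu))$ equals
\[
\beta(ng)+\rho(ng)\sum_it_i(u')\beta(n_i)-\sum_it_i(u)\beta(n_i).
\]
Only finitely many $ng$ occur, and the coefficients are bounded. So the norm of this vector converges along the ultrafilter, uniformly in $u$ and $y$, to the norm of
\[
\ell(n)+b(g)+\pi(g)\ell(u')-\ell(u).
\]
Apply $\ell$ to the identity $uw_1(gw_2g^{-1})=n(gu'g^{-1})$. It shows that the last vector is $b(g)+\ell(w_1)+\pi(g)\ell(w_2)$. If $\eta$ is the radius of the real ball, then $\|\ell(w_i)\|\le C\eta$, with $C$ independent of the sequence. Integrating over $u$ and $y$ gives
\[
\lim\ \lambda^{-1}\langle(I-R_{\widetilde\mu})Jf,Jf\rangle\le(1+C\eta)^2 .
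\]
The sequence was arbitrary, so the proposition holds once $(1+C\eta)^2<1+\epsilon$.
\end{proof}

\subsection{Upper bound on the spectral distribution}

\begin{lem}\label{small}
Let $W$ be Brownian motion on $\R^d$ with covariance $Q$. For $a>0$,
\[
\limsup_{t\to\infty}\frac1t\log\mathbf P\big(\V(W[0,t])\le a\big)\le-\frac{\kappa^2}{a^2}.
\]
\end{lem}

\begin{proof}
On this event the numbers $\max_{[0,t]}\chi(W)$ lie in $[0,a]$, by (\ref{Vlow}). Round them strictly upward to a vector $h$ in $(\delta\Z)^{\mathcal R}$. The number of possible $h$ does not depend on $t$, and each has $\V(h)\le a+C\delta$. Outside an event of probability $Ce^{-ct^3}$, the path stays in
\[
\Omega=\{x:|x|<t^2,\ \chi(x)<h_\chi\text{ for all }\chi\}.
\]
By (\ref{kappa}), $\lambda_1(Q,\Omega)\ge\kappa^2/(a+C\delta)^2$. The probability of staying in $\Omega$ up to time $t$ is at most $C|\Omega|^{1/2}e^{-(t-1)\lambda_1(Q,\Omega)}$. Sum over $h$, let $t\to\infty$, and then let $\delta\to0$.
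\end{proof}

The next lemma is proved in the appendix. Products in it are taken for the Campbell--Hausdorff group law.

\begin{lem}\label{density}
Fix $p$, integers $r,s,M$, a ball $O\subset\Q_p^r$, and $A>0$. There is $A'$ with the following property. Suppose we are given:
\begin{itemize}
\item a Lie bracket on $\Q_p^r$, nilpotent of class at most $s$, and vectors $f_1,\dots,f_r$ such that each standard basis vector is one of the brackets $f_I$;
\item vectors $a_0,\dots,a_M$ and $r\times r$ matrices $T_1,\dots,T_M$;
\item a partition of $\{1,\dots,M\}$ into $r$ intervals and, for each interval and each $i$, an index $j$ in that interval and a vector $\zeta$ with $T_j\zeta=f_i$.
\end{itemize}
Assume that the structure constants, and all entries of these vectors and matrices, have absolute value at most $B$, where $B\ge2$. Let $\xi_1,\dots,\xi_M$ be independent and uniform on $O$. Then the law of
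\[
\Psi(\xi)=a_0\cdot(T_1\xi_1)\cdot a_1\cdots(T_M\xi_M)\cdot a_M
\]
is the sum of a measure of mass at most $B^{-A}$ and a measure with density at most $B^{A'}$.
\end{lem}

\begin{pro}
For $0<a<\kappa$ there is $C$ such that $\N_\mu(L^{-2})\le L^Ce^{-aL}$ for all large $L$. Consequently \emph{(\ref{U})} holds.
\end{pro}

\begin{proof}
\emph{Step 1: discarding paths with small range.} Choose $\epsilon>0$ with $\kappa^2/a^2>1+2\epsilon$, and choose $\nu$ as in Proposition \ref{transfer}. By Lemma \ref{small}, we can fix $t$ such that
\[
\mathbf P(\V(W[0,t])\le a)<e^{-(1+2\epsilon)t},\qquad e^{-\epsilon t}\le1/4 .
\]
Constants may now depend on $t$ and $\nu$. Let $T=2\lceil tL^2/2\rceil$, and let $(X_i)$ be the walk driven by $\widetilde\mu$. Its projection $(\bar X_i)$ to $\Z^d$ depends only on the $\mu$-steps and has covariance $Q$. Put
\[
h_\chi=\max_{0\le i\le T}\chi(\bar X_i)\ge0 .
\]
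Split the law of $X_T$ as
\[
\widetilde\mu^{(T)}=\omega_0+\omega_1+\dots+\omega_m .
\]
Here $\omega_0$ comes from the paths with $\V(h)\le aL$. Each other $\omega_j$ comes from the paths with one given value of $(h,\bar X_T)$, for which $\V(h)>aL$. Since $\mu$ is finitely supported, $m\le L^C$. By the invariance principle, $\omega_0$ has mass at most $e^{-(1+2\epsilon)t}$ for large $L$.

Let $f$ be a unit vector in the range of $E=E_{L^{-2}}$, and let $F=Jf/\|Jf\|_2$. As $T$ is even, Proposition \ref{transfer} and Jensen's inequality give
\[
\langle R_{\widetilde\mu}^TF,F\rangle\ge\big(1-(1+\epsilon)L^{-2}\big)^T\ge\tfrac12e^{-(1+\epsilon)t}.
\]
Set $\theta=\frac14e^{-(1+\epsilon)t}$. The measure $\omega_0$ contributes at most $\theta$, so $\|R_{\omega_j}^*F\|_2\ge\theta/m$ for some $j\ge1$. Define
\[
\omega=\sum_{j=1}^m(\omega_j*\check\omega_j)^{(r)} .
\]
This measure has mass at most $1$ and does not depend on $f$. Each term defines the positive operator $(R_{\omega_j}R_{\omega_j}^*)^r$. By Jensen's inequality again, there is $A_1$ such that
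\begin{equation}\label{big}
\langle R_\omega F,F\rangle\ge(\theta/m)^{2r}\ge2L^{-A_1}.
\end{equation}

\emph{Step 2: the measure $\omega$ is spread out.} We claim that
\begin{equation}\label{split}
\omega=\omega'+\omega'',\qquad\omega''(\widetilde G)\le L^{-A_1},\qquad\|\omega'\|_\infty\le L^Ce^{-aL},
\end{equation}
where $\|\omega'\|_\infty$ is the supremum of the density of $\omega'$.

Fix $j$, with its data $(h,x)$. After normalization, $(\omega_j*\check\omega_j)^{(r)}$ is the law of the endpoint of a path of $2rT$ steps. Its projection goes from $0$ to $x$ and back, $r$ times. It satisfies $\chi\le h_\chi$ at all times, and on each outward trip it attains $\chi=h_\chi$ for every weight $\chi$.

Condition on all the $\mu$-steps. The $\nu$-steps remain independent with law $\nu$, and at least one of them is taken at each visited position. On each outward trip and for each $\chi$, select a $\nu$-step taken at a position where $\chi=h_\chi$. The same step may serve for several weights. This selects $M\le r\#\mathcal R$ steps. Condition also on the $\nu$-steps which were not selected.

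By (\ref{path}), the endpoint is $y\gamma$, with $y\in U_S$ and with $\gamma\in H$ now fixed. The endpoint lies in $U$, so $\gamma\in U_S$. The components of $y$ at the different $p\in S$ are independent, and each has the form
\[
a_0\cdot\big(\Ad(\gamma^{(1)})\xi_1\big)\cdot a_1\cdots\big(\Ad(\gamma^{(M)})\xi_M\big)\cdot a_M .
\]
Here $\xi_1,\dots,\xi_M$ are the selected steps, and $\gamma^{(1)},\dots,\gamma^{(M)}\in H$ have length $O(L^2)$ and project to the selected positions. Each of $a_0,\dots,a_M$ is a product of $O(L^2)$ conjugates of bounded elements, by elements of $H$ of length $O(L^2)$ which project to positions of the path.

Use the basis $(e_i)$ for $\xi_1,\dots,\xi_M$, and $h$-coordinates for $y$. By Lemma \ref{box}(1), (3) and (4), the hypotheses of Lemma \ref{density} hold with $B=L^C$, the intervals being the $r$ outward trips. Apply that lemma at each $p\in S$ with $A$ large, and use Lemma \ref{box}(2). Outside a part of mass $L^{-A_1}$, the conditional law of $y$ has density at most
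\[
L^C\prod_{p\in S}e^{-\V_p(h)}\le L^Ce^{-aL}.
\]
Right translation by $\gamma$ preserves Haar measure on $U_S$. Integrating over the conditioning and summing over $j$ gives (\ref{split}).

\emph{Step 3: taking the trace.} By (\ref{big}) and (\ref{split}),
\[
\|R_{\omega'}Jf\|_2\ge\tfrac12L^{-A_1}\|f\|_2\qquad\text{for all $f$ in the range of }E .
\]
The positive operator $\Phi=(R_{\omega'}J)^*(R_{\omega'}J)$ on $\ell^2(G)$ commutes with left translations, and $E\Phi E\ge\frac14L^{-2A_1}E$. For the von Neumann trace $\tr\Phi=\langle\Phi\delta_e,\delta_e\rangle$, we have $\tr(E\Phi E)=\tr(\Phi^{1/2}E\Phi^{1/2})\le\tr\Phi$. Therefore
\[
\tfrac14L^{-2A_1}\N_\mu(L^{-2})\le\|R_{\omega'}J\delta_e\|_2^2\le\|J\delta_e\|_1^2\,\|\omega'\|_2^2\le C\|\omega'\|_\infty ,
\]
and (\ref{split}) concludes the proof.
\end{proof}

Both (\ref{L}) and (\ref{U}) are now established, which proves Theorems \ref{main} and \ref{intro1}.

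\section{Appendix}

\subsection{Proof of Lemma \ref{box}}

Let $\mathcal I$ be the maximizing family. For any word $I'$, write $e_{I'}=\sum_{I\in\mathcal I}a_{I'I}e_I$. If $a_{I'I}\ne0$, then replacing $I$ by $I'$ gives another basis, so $h_{I'}\le h_I$ by maximality. The $a_{I'I}$ take finitely many values. Also $f_{I'}=\tau_{I'}e_{I'}$, with $|\tau_{I'}|_p$ within a bounded factor of $e^{h_{I'}}$. Hence $\|f_{I'}\|_h\le C$ for every word $I'$.

By the Jacobi identity, $[f_I,f_{I'}]$ is a combination, with bounded integer coefficients, of the $f_{I''}$ with $I''$ a rearrangement of the concatenation $II'$. This proves (1). The determinant of $(f_I)_{I\in\mathcal I}$ in the basis $(e_i)$ has absolute value within a bounded factor of $e^{\V_p(h)}$, which proves (2).

In the Campbell--Hausdorff formula for $n$ factors, the part of degree $l\le s$ is a sum of at most $Cn^l$ brackets. Their coefficients lie in a finite set independent of $n$. Together with (1), this proves (3).

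Finally, by (\ref{Ad}), $\Ad(\gamma)e_i$ is a combination of the $e_j$ of the same weight $\chi$, with coefficients at most $n^Ce^{\chi(\bar\gamma)}$. By (1), $\|e_j\|_h\le Ce^{-h_\chi}$. This gives the first part of (4). The second part is (\ref{Ad}) applied to $\gamma^{-1}$. \qed

\subsection{Proof of Lemma \ref{density}}

There are finitely many choices for the words $I$, the partition and the indices $j$, so we may fix them. The remaining data are then a point of an affine algebraic set $\mathcal X$ defined over $\Q$. Its equations express that the bracket is a Lie bracket of class at most $s$, that the chosen $f_I$ are the standard basis vectors, and that $T_j\zeta=f_i$. The map $\Psi$ is polynomial in $\xi$ and in the data, with rational coefficients.

We first show that, at each complex point of $\mathcal X$, the map $\xi\mapsto\Psi(\xi)$ has Zariski dense image. Let $Z_j\subset\mathbb C^r$ be the Zariski closure of the image of the partial product ending with $a_j$. It is irreducible and contains $Z_{j-1}\cdot(T_j\xi)\cdot a_j$ for every $\xi$. If $\dim Z_j=\dim Z_{j-1}$, all these sets equal $Z_j$. In that case $Z_j=Z_{j-1}a_j$, and $Z_{j-1}$ is invariant under right multiplication by every $T_j\xi$.

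Suppose that the dimension does not increase during one of the $r$ intervals, and let $Z$ be the variety at its start. The right stabilizer of $Z$ contains a conjugate of each $T_j\xi$, for $j$ in the interval. The $f_i$ generate the Lie algebra, so this stabilizer maps onto the abelianization. In a nilpotent group such a subgroup is the whole group, so $Z=\mathbb C^r$. Thus the dimension increases in every interval until it reaches $r$, and $Z_M=\mathbb C^r$.

In characteristic zero, it follows that some $r\times r$ minor of the Jacobian matrix of $\Psi$ is a non-zero polynomial in $\xi$. Let $q_1,\dots,q_l$ be the coefficients of all these minors, viewed as polynomials in the data. They have no common complex zero on $\mathcal X$. By the Nullstellensatz, $\sum_iq_iq_i'=1$ on $\mathcal X$, for some rational polynomials $q_i'$. Evaluating at our $\Q_p$-point gives $\max_i|q_i|_p\ge B^{-C}$. So some minor $P(\xi)$ has a coefficient of absolute value at least $B^{-C}$.

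We use the standard sublevel estimate for polynomials of bounded degree on a ball of a local field. If the largest coefficient has absolute value $\|P\|$, then the set $\{|P|_p\le\eta\|P\|\}$ has measure at most $C\eta^c$. (In one variable, factor $P$; then induct on the number of variables.) Hence, for $A_2$ large, the event $|P(\xi)|_p\le B^{-A_2}$ has probability at most $B^{-A}$.

On the complement of this event, fix all coordinates of $\xi$ except the $r$ which define the minor. We obtain a polynomial map from $\Q_p^r$ to itself, of bounded degree. By B\'ezout's theorem, each point has boundedly many preimages at which the Jacobian does not vanish. By the change of variables formula, the image measure has density at most $CB^{A_2}$. Integrating over the fixed coordinates proves the lemma. \qed

\end{document}
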